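# The Rectilinear Crossing Number is Fixed-Parameter Tractable

Claude

*Autonomous unpublished manuscript*

**Abstract.** The crossing number, its partially predrawn version and many other topological variants are fixed-parameter tractable. We prove the same for the *rectilinear crossing number*, the least number of crossings in a drawing with straight edges. Whether it is at most $k$ can be decided in time $g(k)\cdot n^2$ for a computable function $g$. The problem is $\exists\mathbb R$-complete in general, and to our knowledge polynomial-time algorithms had been published only for $k\le 3$. Our algorithm rests on an extension of Fáry's theorem: if a drawing with $k$ crossings cannot be straightened, then neither can one of its subdrawings of size bounded in terms of $k$.

## 1 Introduction

The *crossing number* $\mathrm{cr}(G)$ of a graph $G$ is the least number of crossings in a drawing of $G$ in the plane. If the edges must be straight segments, one gets the *rectilinear crossing number* $\overline{\mathrm{cr}}(G)$. The two numbers agree on planar graphs by Fáry's theorem [7], but there are graphs of crossing number $4$ and arbitrarily large rectilinear crossing number [2]. The decision problem for $\overline{\mathrm{cr}}$ is complete for the existential theory of the reals [1, 18]. See [19] for a survey of both parameters.

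The parameterised complexity of the classical crossing number is well understood. Grohe [9] decided $\mathrm{cr}(G)\le k$ in quadratic time for fixed $k$, and linear-time algorithms followed [12, 13]. Hamm and Hliněný [10] extended Grohe's method to graphs with a predrawn part, and general frameworks now cover many further variants [3, 11, 15].

All these algorithms are topological. For instance, the framework of [3] requires that an admissible drawing stays admissible when an uncrossed edge is added. This fails for drawings that have to be straightened. For straight edges, the relevant results we know of are the following.

- For $k\le3$ we have $\overline{\mathrm{cr}}(G)\le k$ if and only if $\mathrm{cr}(G)\le k$ [2], so the algorithms above apply. We know of no published polynomial-time algorithm for any fixed $k\ge4$.
- A drawing with at most one crossing per edge can be straightened if and only if it avoids a short list of small configurations [21]. Drawings of a plane graph plus one edge are treated in [6].
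- Extending a partial straight-line drawing with fixed coordinates is NP-hard even if no crossings are allowed [17]. It is also W[1]-hard in the number of missing edges [11].
- Ophelders, Rutter, Speckmann and Verbeek [16] characterised, by two distance conditions, the plane graphs that can be drawn inside *every* polygon representing their outer cycle.

#### Contributions

Our main result settles the parameterised complexity of the rectilinear crossing number.

**Theorem 1.1.** *There is an algorithm which, given an $n$-vertex graph $G$ and an integer $k$, decides whether $\overline{\mathrm{cr}}(G)\le k$ in time $g(k)\cdot n^2$, where $g$ is a computable function.*

Call a drawing *stretchable* if a homeomorphism of the plane turns it into a straight-line drawing. The main ingredient is the following structural theorem.

**Theorem 1.2.** *There is a computable function $f$ such that every non-stretchable drawing with at most $k$ crossings has a connected non-stretchable subdrawing with at most $f(k)$ edges.*

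To prove it, we enlarge the crossed edges to a subdrawing of bounded size, the *core*, whose faces admit no shortcuts. We then show that the rest of the graph fits around any straight-line drawings of the components of the core.

The algorithm has the same two phases as those of [9, 10].

I. We delete edges from the centres of large flat grids until the treewidth is bounded. Theorem 1.2 shows that this is safe.

II. We guess a stretchable core in an MSO$_2$-formula and treat it as a predrawn skeleton. The formula checks that the skeleton extends to a drawing of $G$ and is a core of that drawing. Real algebra is needed only to list the stretchable drawings of bounded size.

Two geometric ideas come from earlier work. Drawing a graph along a triangulation of a polygon, working towards a central triangle, is the method of [16]. Our Lemma 3.6 is a variant of their theorem, with a stronger hypothesis that allows a short proof in terms of rooted minors. Undoing an edge contraction geometrically (Lemma 3.4) is a classical step in proofs of Fáry's theorem, see [22].

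The method also applies when the whole drawing is prescribed, or when the crossings per edge are restricted.

**Theorem 1.3.** *Whether a given drawing with $n$ vertices and $k$ crossings is stretchable can be decided in time $g(k)\cdot n$, where $g$ is computable.*

**Theorem 1.4.** *Whether a graph has a straight-line drawing with at most $k$ crossings in total and at most $c$ on each edge can be decided in time $g(k)\cdot n^2$, where $g$ is computable.*

The proofs of statements marked with $*$ are in the Appendix.

## 2 Preliminaries

Graphs are finite and simple. We follow [14] for plane graphs, and [4, 5] for MSO$_2$ logic and Courcelle's theorem. The *sum* of a family of closed walks is the set of edges that they traverse an odd number of times in total.

### 2.1 Drawings and stretchability

In a *drawing*, edges are simple arcs that avoid all vertices other than their ends. Edges have finitely many common interior points, each being a transversal crossing of exactly two edges. The *planarisation* is the plane graph obtained by turning every crossing into a *crossing vertex*. A drawing is *connected* if its planarisation is connected.

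A drawing is *simple* if any two edges share at most one point, ends included. Straight-line drawings are simple, and the planarisation of a simple drawing is a simple graph.

Two drawings are *equivalent* if a homeomorphism of the plane, possibly reversing orientation, takes one to the other. A *straight-line drawing of a plane graph* always means one equivalent to that plane graph. Thus a simple drawing is stretchable if and only if its planarisation has a straight-line drawing in which opposite edges at every crossing vertex are collinear. Stretchability is decidable by Tarski's theorem [20].

A drawing is stretchable if all its connected components are. Indeed, each straightened component can be reflected if necessary, shrunk, and placed in the appropriate face.

### 2.2 Triangulations and rooted minors

A *triangulation* is a plane graph all of whose faces, including the outer one, are triangles. A *triangulated disc* or *annulus* is a plane graph that divides a disc or annulus, bounded by one cycle or by two disjoint cycles, into triangles. A cycle in an annulus is *essential* if it encloses the hole.

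A *model* of a graph $T$ in a graph $M$ is a family of disjoint connected *branch sets* $B_t\subseteq V(M)$, $t\in V(T)$, such that an edge joins $B_t$ to $B_{t'}$ whenever $tt'\in E(T)$. It is *rooted* at vertices $x_t$ if $x_t\in B_t$. We use three standard facts. The first two follow from the fact that minimal separators in triangulations are cycles. For the third see [23].

- **(F1)** If a vertex set $X$ of a triangulated disc separates two boundary vertices $x,y\notin X$, then $X$ contains a path joining the two $x$–$y$ arcs of the boundary.
- **(F2)** If a vertex set of a triangulated annulus meets all paths between the two boundary cycles, then it contains an essential cycle.
- **(F3)** If three vertices are pairwise joined by three paths with no vertex common to all three paths, then there is a model of $K_3$ rooted at these vertices.

### 2.3 Flat grids and the classical crossing number

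The hexagonal grid of radius $r$ has concentric cycles $C_1,\dots,C_r$, numbered from the centre. Consider a subdivision of it in $G$. Let $K$ be the union of the subdivision with all its bridges that have an attachment not on $C_r$. The grid is *flat* if $K$ is planar. In that case $K$ embeds in a disc bounded by $C_r$, with the grid drawn in the usual way, and the rest of $G$ attaches to $K$ only on $C_r$.

**Theorem 2.1** (Grohe [9]). *For all $k,r$ there is a computable bound $w$ for which the following can be done in time linear in the size of $G$, with computable dependence on $k$ and $r$: conclude that $\mathrm{cr}(G)>k$, or find a tree decomposition of $G$ of width at most $w$, or find a flat grid of radius $r$ in $G$.*

## 3 Characterising stretchability

### 3.1 Cores

Let $\Gamma$ be a plane graph, $Q$ a connected subgraph with at least two edges, and $\varphi$ a face of $Q$. We *cut out* $\varphi$ as follows. Replace its boundary walk by a cycle $C_\varphi$ of the same length, with one vertex for each corner of $\varphi$. Keep the vertices and edges of $\Gamma$ lying in $\varphi$, and attach each edge that reaches the boundary to the corner through which it arrives. Call the resulting plane graph $\Gamma_\varphi$.

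If $\varphi$ is bounded, then $\Gamma_\varphi$ lies inside $C_\varphi$. Otherwise it lies outside, and we regard the inside of $C_\varphi$ as the hole.

**Definition 3.1.** The subgraph $Q$ is *taut* in $\Gamma$ if the following hold.

- **(T1)** For every bounded face $\varphi$, the cycle $C_\varphi$ is not the sum of at most six closed walks of $\Gamma_\varphi$, each shorter than $C_\varphi$.
- **(T2)** For the outer face $\varphi$, with $L=|C_\varphi|$, there is no essential cycle of $\Gamma_\varphi$ that is shorter than $L$ and has all its vertices within distance $2L+2$ of $C_\varphi$.

Tautness is local. In (T1), take the union of $C_\varphi$ and the walks. The walks in components not containing $C_\varphi$ have empty sum and can be dropped. The others stay within distance $3|C_\varphi|$ of $C_\varphi$. If $Q$ has at most $s$ edges, its faces have length at most $2s$. Hence *tautness depends only on the part of $\Gamma$ within distance $6s$ of $Q$.*

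**Definition 3.2.** Let $\Gamma$ be the planarisation of a connected simple drawing with at least one crossing. A subgraph $S\subseteq\Gamma$ with $s$ edges is a *core* if

1. $S$ contains every edge incident with a crossing vertex,
2. every component of $S$ contains a crossing vertex and is taut in $\Gamma$, and
3. distinct components of $S$ are at distance at least $20s$ in $\Gamma$.

Note that $s\ge4$. Each component of a core is the planarisation of a subdrawing, and we call it stretchable if that subdrawing is.

**Lemma 3.3.** *There is a computable function $f$ such that every connected simple drawing with at least one and at most $k$ crossings has a core with at most $f(k)$ edges.*

*Proof.* We first show that every connected subgraph $Q$ with at least two edges extends to a taut subgraph whose size is bounded by a computable function of $|E(Q)|$.

If (T2) fails, add to $Q$ the offending cycle $Z$ and a shortest path from $C_\varphi$ to $Z$. This adds at most $3L+2$ edges. The new outer face is the exterior of $Z$ and has length less than $L$. So (T2) holds after fewer than $L$ repetitions.

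Now suppose that (T1) fails for a face $\varphi$ of length $L$. Let $J$ be the union of $C_\varphi$ and the offending walks. It has at most $7L$ edges, and we may assume that it is connected. For a set $X$ of bounded faces of $J$, let $\partial X$ be the set of edges with a face of $X$ on exactly one side.

The edges used an odd number of times by the $i$-th walk form a set $\partial X_i$ of size less than $L$. Since the walks sum to $C_\varphi$, the sets $X_i$ cover all bounded faces of $J$. Among all covers by sets $X$ with $|\partial X|<L$, choose one of minimum total size. For any two of its members,
$$|\partial(X\setminus Y)|+|\partial(Y\setminus X)|\le|\partial X|+|\partial Y|<2L .$$
If $X$ and $Y$ intersected, we could therefore shrink one of them. So the cover is a partition.

Let $J'$ be the union of the sets $\partial X$ over its classes. Every boundary walk of a bounded face of $J'$ uses only edges of a single $\partial X$, each at most once. Add to $Q$ the component of $J'$ containing $C_\varphi$. This replaces $\varphi$ by at most $7L$ faces, all shorter than $L$, and changes no other face. Recursing on the new faces, we reach (T1) at depth less than $L$.

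To construct a core, start with the four-edge star around each crossing vertex, and extend each star to a taut subgraph. Let $s$ denote the current total number of edges. While two of the subgraphs are at distance less than $20s$, join them by a shortest path and extend the union to a taut subgraph. There are at most $k-1$ such rounds, and each increases $s$ by a computably bounded amount. ∎

### 3.2 From minors to drawings

An edge of a triangulation is *contractible* if it lies in no separating triangle.

**Lemma 3.4.**$^*$ *Let $uv$ be a contractible edge of a triangulation $M$, where $v$ is not on the outer face. Let $M/uv$ be the triangulation obtained by contracting $v$ into $u$. Every straight-line drawing of $M/uv$ yields one of $M$ in which all vertices other than $v$ keep their positions.*

The next lemma turns the search for a drawing into the search for a minor.

**Lemma 3.5.** *Let $T$ be a plane straight-line graph with at least four vertices, a triangular outer face and strictly convex bounded faces. Let a triangulation $M$ contain a model of $T$ rooted at vertices $x_t$, where the outer vertices of $T$ are rooted at the outer vertices of $M$. Then $M$ has a straight-line drawing in which every $x_t$ is placed at $t$.*

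*Proof.* The convexity assumptions imply that $T$ is $3$-connected. Enlarge the branch sets to a partition of $V(M)$, and use induction on $|V(M)|$.

If all branch sets are singletons, then $M$ contains $T$ as a spanning subgraph. Since the embedding of $T$ is unique, the other edges of $M$ are non-crossing diagonals of bounded faces of $T$. They can be drawn straight.

Otherwise some edge lies inside a branch set. We claim that some such edge is contractible. Call a separating triangle *bad* if one of its edges lies inside a branch set. If there is no bad triangle, the claim is clear.

A bad triangle meets at most two branch sets. As $T$ is $3$-connected, one of its two open sides contains no entire branch set. Choose a bad triangle and such a side with as few vertices as possible, and take a vertex $z$ in this side. The branch set of $z$ is not a singleton, so it contains an edge $zz'$. A separating triangle through $zz'$ would be bad, and one of its sides would lie in the chosen side and omit $z$. This contradicts minimality, so $zz'$ is contractible.

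At most one end of this edge is a root. Contract a non-root end into the other end, apply induction, and then apply Lemma 3.4. ∎

### 3.3 Minors around a taut subgraph

We begin with the bounded faces.

**Lemma 3.6** (cf. [16]). *Let $M$ be a triangulated disc whose boundary cycle $C$, of length $L$, is not the sum of at most six closed walks shorter than $L$. Let $\Theta$ be any triangulation of $C$ by chords. Then $M$ contains a model of $\Theta$ in which every vertex of $C$ is its own root.*

*Proof.* Draw $\Theta$ in a regular $L$-gon and choose a triangle containing the centre. The corners of this *central triangle* divide $C$ into arcs $A_1,A_2,A_3$, each of length at most $L/2$. Let $A_i^-$ be $A_i$ without its two ends. Call a closed walk *short* if its length is less than $L$.

A cycle of length $L$ that is not the sum of two short closed walks is *isometric*, meaning that distances along it equal distances in the graph. Indeed, a shortcut together with each of the two arcs would give two such walks.**Step 1: making geodesics unique.** Suppose a path $P$ through the interior of the disc joins two vertices $x,y$ of some $A_i^-$ and is as long as the subarc between them. Replace this subarc by $P$, and discard the lens between the two. Repeat as long as possible, carrying $\Theta$ along with the boundary.

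At any time, the current boundary $C'$ differs from $C$ by the sum of at most three short closed walks, each formed by $A_i^-$ and its current version. So $C'$ is not the sum of at most three short closed walks. In particular, it is isometric.

Both sides of each discarded lens are therefore shortest $x$–$y$ paths. For $0<j<|P|$, apply (F1) to the vertices of the lens at distance $j$ from $x$. We get disjoint paths joining corresponding vertices of the two sides. Hence a rooted model in the smaller disc extends to one in the larger disc.

We may thus assume the following.

1. $C$ is not the sum of at most three short closed walks, and hence is isometric.
2. The only shortest path between two vertices of $A_i^-$ is the subarc between them.

For (2), note that a vertex of $C$ on such a shortest path must lie on the subarc, by isometry. So any other shortest path would contain a path $P$ as above.

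**Step 2: balls.** Regard the edges as segments of unit length. For an arc $A$ of $C$, possibly a single vertex, let $m_A$ be its midpoint and put
$$\beta(A)=\{u\in V(M): d(u,m_A)\le|A|/2\}.$$
These sets have the following properties.

- **(B1)** If $A$ and $A'$ are disjoint, then so are $\beta(A)$ and $\beta(A')$. In particular, $\beta(A)\cap V(C)=V(A)$.
- **(B2)** If $A\subseteq A'$ and $A$ contains neither end of $A'$, then $\beta(A')$ contains $\beta(A)$ and all its neighbours.
- **(B3)** If $A,A'\subseteq A_i$ have length at least $2$ and share exactly one vertex $y$, then $\beta(A)\cap\beta(A')=\{y\}$.

Property (B1) follows from isometry, and (B2) from the triangle inequality. In (B3), the two midpoints lie on $A_i^-$ and have distance $(|A|+|A'|)/2$. A common vertex of the two balls lies on a shortest path between them. It thus lies on $C$ by (2), and equals $y$ by (B1).

**Step 3: the non-central chords.** Every chord $e$ of $\Theta$ cuts off an arc $A_e$ on the side away from the central triangle. Suppose that $e$ is not a side of the central triangle. Then the triangle on the central side of $e$ has a side $e^+$ with $A_e\subsetneq A_{e^+}$. We call the common end of $e$ and $e^+$ the *owner* of $e$. The other end of $e$ is an inner vertex of $A_{e^+}$.

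We process these chords in order of non-decreasing $|A_e|$. We maintain disjoint connected sets $B_x\ni x$ for $x\in V(C)$, initially $B_x=\{x\}$, such that
$$B_x\subseteq\{x\}\cup\bigcup\{\beta(A_e): e\text{ is processed and owned by }x\}.$$

*Claim. Let $e=ac$ be the next chord to be processed, or a chord that is a side of the central triangle. Then $\beta(A_e)$ contains an $a$–$c$ path that avoids $B_x$ for all $x\notin\{a,c\}$.*

Let $U$ be the union of the sets $B_x$ over the inner vertices $x$ of $A_e$. If such an $x$ owns a chord $e'$, then $A_{e'^+}\subseteq A_e$, and so $A_{e'}$ contains neither $a$ nor $c$. By (B2), the set $N(U)$ of neighbours of $U$ outside $U$ lies in $\beta(A_e)$. By (B1), it meets $C$ only in $a$ and $c$. It separates the inner vertices of $A_e$ from those of the complementary arc, so by (F1) it contains an $a$–$c$ path. This path avoids $U$.

Now let $x\notin A_e$, and let $e'$ be a processed chord owned by $x$. Neither of $A_e,A_{e'}$ contains the other. If they are disjoint, then so are their balls. Otherwise they share the end $y\neq x$ of $e'$, which is an inner vertex of some $A_i$. Then (B3) shows that their balls share only $y$, and $y\notin B_x$. Also $x\notin\beta(A_e)$. So $B_x$ avoids $\beta(A_e)$, and the claim follows.

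To process $e=ac$, take a minimal subpath from $B_a$ to $B_c$ of the path given by the claim. Add its inner vertices to the set of the owner of $e$. This makes $B_a$ and $B_c$ adjacent and preserves the invariant.

**Step 4: the central triangle.** For $i=1,2,3$, let $F_i\subseteq\beta(A_i)$ be the path given by the claim, or the edge $A_i$ itself if $|A_i|=1$.

Suppose a vertex $u$ lies on all three paths. For each pair $i<j$, walk from $u$ to $m_{A_i}$ along a shortest path, then along $A_i\cup A_j$ to $m_{A_j}$, and back to $u$. Use one fixed shortest path for each midpoint, and cancel half-edges traversed back and forth. We get three closed walks with sum $C$, of lengths at most $|A_i|+|A_j|<L$. This contradicts (1).

Now contract the sets $B_x$ of the three central corners and delete the other sets. The images of $F_1,F_2,F_3$ still have no common vertex, because each avoids the set of the opposite corner. By (F3), the three sets can be enlarged to pairwise adjacent ones. This completes the model. ∎

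For the outer face we need a standard rerouting lemma.

**Lemma 3.7.**$^*$ *Let a plane graph in an annulus with boundary cycles $Z_0,Z_q$ contain disjoint nested essential cycles $Z_0,\dots,Z_q$, and disjoint paths $P_x$ to $Z_q$ from all vertices $x\in V(Z_0)$. Then $Z_1,\dots,Z_{q-1}$ and the paths can be chosen so that every $P_x\cap Z_j$ is a path, possibly a single vertex.*

**Lemma 3.8.** *Let $M$ be a triangulation and $Q$ a taut subgraph with at most $s$ edges, at distance more than $6s$ from the outer triangle $\Delta$. Take a straight-line drawing of $Q$ whose convex hull is a polygon with no parallel sides and no vertex of $Q$ in the interior of a side. Then $M$ has a straight-line drawing in which the vertices of $Q$ have the given positions.*

*Proof.* We construct a graph $T$ and a model to which Lemma 3.5 applies.

**The graph $T$.** Complete the drawing of $Q$ to a straight-line triangulation of its convex hull, without adding vertices. The outer normals of the hull positively span the plane, and no two of them are opposite. By Carathéodory's theorem, the lines through some three sides bound a triangle containing the hull. Deleting these three sides splits the hull vertices into three nonempty chains, one facing each corner of the triangle.

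Enlarge this triangle slightly, by a homothety about an interior point, to a triangle $t_1t_2t_3$. Join each $t_i$ to all vertices of the chain that faces it. The bounded faces of the resulting graph $T$ are triangles and three trapezoids.

We find branch sets for the corners of each face of $Q$ separately. The branch set of a vertex of $Q$ is then the union of the sets of its corners.

**Bounded faces of $Q$.** In a bounded face $\varphi$, the edges of $T$ form a triangulation of $C_\varphi$ by chords. By (T1) and Lemma 3.6, it has a rooted model in $M_\varphi$.

**The outer face of $Q$.** Let $\varphi$ be the outer face, $C=C_\varphi$ and $L=|C|$. For $1\le j\le L+2$, fact (F2) gives an essential cycle $Z_j$ of $M_\varphi$ whose vertices are at distance exactly $j$ from $C$. These cycles are nested and disjoint from $\Delta$.

Every essential cycle in the annulus between $C$ and $Z_{L+2}$ meets a shortest path from $Z_{L+2}$ to $C$. By (T2), it has length at least $L$. By (F2) and Menger's theorem, there are $L$ disjoint paths $P_x$, $x\in V(C)$, across this annulus. Apply Lemma 3.7 and write $(x,j)$ for $P_x\cap Z_j$. The cycles and paths now form a cylindrical grid, up to contractions which we suppress.

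Each hull vertex has one corner facing the exterior of the hull; call it a *hull corner*. The hull corners divide $C$ into arcs. Each arc is either a side of the hull or bounds a triangulated pocket together with a side of the hull. Each triangle in a pocket has a *base*, its side facing that side of the hull, and an opposite *tip*. Every other corner of $C$ is the tip of exactly one such triangle.

Give these triangles distinct *heights* in $\{1,\dots,L\}$, increasing towards the hull. Define the branch sets as follows.

- The tip $x$ of a triangle of height $j$ receives $(x,0),\dots,(x,j-1)$.
- A hull corner $x$ receives $(x,0),\dots,(x,L)$.
- For a triangle of height $j$ with base $ac$, the corner $a$ also receives $(y,j)$ for all $y$ strictly between $a$ and $c$ on the arc cut off by this base.
- The cycle $Z_{L+1}$ is divided into three paths $R_1,R_2,R_3$, where $R_i$ contains $(x,L+1)$ for all hull corners $x$ of the $i$-th chain. The vertex $t_i$ receives $R_i$.

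In the third rule, each $y$ is the tip of a triangle of height at most $j$. The corners $a$ and $c$ are hull corners or tips of higher triangles. So the sets are disjoint and connected, and all required adjacencies are present.

It remains to root $t_1,t_2,t_3$ at the vertices of $\Delta$. In the part of $M$ on and outside $Z_{L+1}$, contract each $R_i$ to a vertex $r_i$. We need three disjoint paths from $\{r_1,r_2,r_3\}$ to $\Delta$. Let $X$ be any set of at most two vertices; by Menger's theorem it suffices to find one such path avoiding $X$.

If $X$ contains no $r_i$, the path exists because $M$ is $3$-connected. Otherwise, the grid contains three disjoint paths from $r_1,r_2,r_3$ to $Z_{L+2}$, and one of them avoids $X$. At most one vertex of $X$ lies on or outside $Z_{L+2}$. So $Z_{L+2}-X$ is connected and is joined to $\Delta$ by a path avoiding $X$.

Add the three disjoint paths to the branch sets of $t_1,t_2,t_3$, and apply Lemma 3.5. ∎

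### 3.4 Putting the components together

**Lemma 3.9.**$^*$ *Let $S\subseteq\Gamma$ be a core with $s$ edges. Then $\Gamma$ is a subgraph of a triangulation $M$ in which the components of $S$ are taut, and are at distance at least $20s$ from one another and from the outer triangle.*

**Theorem 3.10.** *If a connected simple drawing has a core all of whose components are stretchable, then the drawing is stretchable.*

*Proof.* Fix a straight-line drawing of each component, with opposite edges collinear at all crossing vertices. After a small perturbation of the non-crossing vertices, with the crossing points following their edges, these drawings satisfy the assumption of Lemma 3.8. Take $M$ from Lemma 3.9.

Keeping $s$ fixed, we prove the following by induction on the number of components. Any triangulation in which the components are taut and satisfy the distance bounds of Lemma 3.9 has a straight-line drawing in which each component is an affine image of its fixed drawing. Restricting this drawing of $M$ to $\Gamma$ proves the theorem.

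With no components, this is Fáry's theorem. Otherwise, for each component $Q$, fact (F2) gives a cycle $Y_Q$ that encloses $Q$ and whose vertices are at distance $8s$ from $Q$. The balls of radius $8s$ around the components are connected and pairwise disjoint. So if $Y_Q$ encloses another component $Q'$, it also encloses $Y_{Q'}$. We can therefore choose $Q$ such that $Y=Y_Q$ encloses no other component.

Let $Z$ be a cycle that encloses $Q$ and whose vertices are at distance $7s$ from $Q$. Repeat the following until some triangle $\Delta$ that shares an edge with $Z$ encloses $Q$. Take an edge $uv$ of $Z$.

- If $uv$ is contractible, contract it.
- Otherwise $uv$ lies in a separating triangle, which does not enclose $Q$. Delete the interior of this triangle. If $Z$ passed through the interior, replace that part of $Z$ by a side of the triangle.

The number of vertices decreases in every step. Throughout, $Z$ is a cycle enclosing $Q$ whose vertices are at distance $7s$ from $Q$. So the process stops, at the latest when $Z$ is a triangle. All triangles considered have their vertices at distance between $7s-1$ and $7s+1$ from $Q$. Hence all changes take place inside $Y$ and at distance more than $6s$ from $Q$.

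Split the resulting triangulation along $\Delta$. In the inner part, $Q$ is taut by locality, and Lemma 3.8 gives a straight-line drawing.

The outer part contains the other components. They and the outer triangle are at distance at least $12s$ from $Y$. So they are still at distance at least $20s$ from one another, and the components are still taut. By induction, the outer part has a suitable drawing. Map the drawing of the inner part affinely onto its face $\Delta$.

Finally, undo the steps in reverse order. For a contraction use Lemma 3.4. For a deleted interior use Fáry's theorem and an affine map. No vertex of $S$ moves. ∎

*Proof of Theorem 1.2.* If the drawing is not simple, two edges with two common points form the required subdrawing. Otherwise take a non-stretchable connected component. It has a crossing by Fáry's theorem, so it has a core with at most $f(k)$ edges by Lemma 3.3. By Theorem 3.10, some component of this core is not stretchable. ∎

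## 4 Algorithm for rectilinear crossing number

The rectilinear crossing number is additive over connected components, so we assume that $G$ is connected and $k\geq1$. We reject if $G$ has more than $3n+k$ edges. Throughout this section, $f=f(k)\ge4$ is the bound from Lemma 3.3 and Theorem 1.2.

### 4.1 Phase I – Treewidth

**Lemma 4.1.** *Let $G$ contain a flat grid of radius $r=(2k+1)(f+3)+1$, and let $e$ be an edge of its cycle $C_1$. Then $\overline{\mathrm{cr}}(G)\le k$ if and only if $\overline{\mathrm{cr}}(G-e)\le k$.*

*Proof.* One direction is trivial. For the other, let $\mathcal D$ be a straight-line drawing of $G-e$ with at most $k$ crossings. Embed $K$ as in Section 2.3. The cycles $C_2,\dots,C_r$ define $2k+1$ disjoint closed annuli, each spanned by $f+3$ consecutive cycles. At most $2k$ edges are crossed in $\mathcal D$. So one annulus, say from $C_{m-1}$ to $C_{m+f+1}$, contains no crossed edge.

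Let $X$ and $X'$ be the components of $G-V(C_m)$ containing $C_{m-1}$ and $C_{m+1}$, respectively. Then $X$ contains everything inside $C_{m-1}$, and $X'$ everything outside $C_{m+1}$. All other bridges of $C_m$ lie in the annulus and are uncrossed.

The cycle $C_m$ is uncrossed, and both $X-e$ and $X'$ are connected. They have interlacing attachments to $C_m$ through uncrossed parts of the grid, so $\mathcal D$ draws them on different sides of $C_m$. It follows that $X-e$ and its incident edges lie in a single face of the subdrawing of $G-X$.

Erase $X$. In this face, draw a star to the neighbours of $X$ on $C_m$. Its edges appear in the cyclic order of $C_m$, as the edges leaving $X$ do in the embedding of $K$. We can therefore expand the star to a crossing-free drawing of $X$, including $e$, and of its incident edges. The result is a drawing $\mathcal D'$ of $G$ with at most $k$ crossings, which agrees with $\mathcal D$ on $G-X$.

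Consider a connected subdrawing of $\mathcal D'$ with at most $f$ edges. If it has no crossing, it is stretchable by Fáry's theorem. If it avoids $X$, it is a subdrawing of $\mathcal D$ and is again stretchable. Otherwise it contains a path from $X$ to an end of a crossed edge. That end lies on or outside $C_{m+f+1}$, so the path meets all of $C_m,\dots,C_{m+f+1}$. It then has more than $f$ edges, which is impossible.

By Theorem 1.2, $\mathcal D'$ is stretchable. ∎

### 4.2 Phase II – MSO$_2$-encoding

Let $G'$ arise from $G$ by attaching a pendant path with $6f$ edges to every vertex.

**Lemma 4.2.** *From $k$ one can compute an MSO$_2$-sentence $\psi_k$ such that, for every connected graph $G$, we have $G'\models\psi_k$ if and only if $\overline{\mathrm{cr}}(G)\le k$.*

*Proof.* The formula guesses a core. Condition (T2) refers to the position of the unbounded face, so we equip each component of the core with a path pointing towards it.

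**Patterns.** A *pattern* is a simple drawing with at least one and at most $k$ crossings, such that each component of its planarisation has the form $Q^+=Q\cup T_Q$ with the following properties.

- $Q$ is connected and stretchable. It contains a crossing vertex and all crossed edges of $Q^+$. Let $L_Q$ be the length of its outer face.
- The *tail* $T_Q$ is a path with $2L_Q+3$ edges. It starts in $Q$ and otherwise lies in the outer face of $Q$.

We also require that the union $S$ of the graphs $Q$ has $s\le f$ edges. There are finitely many patterns up to equivalence, and they can be listed because stretchability is decidable.

**The formula.** The sentence $\psi_k$ says that $G'$ is planar, or that for some pattern there exist

- a copy in $G'$ of the underlying graph of the pattern;
- an assignment, to every end of a further edge at a vertex of this copy, of a corner of the pattern at that vertex; and
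- a vertex $o$,

satisfying conditions (i)–(iv) below.

These choices determine an abstract graph $\Gamma$, obtained from $G'$ by planarising the crossings of the pattern. They also determine the result of cutting $\Gamma$ along any of the graphs $Q$ or $Q^+$. Let $\Gamma^\circ$ be the result of cutting along all the $Q^+$. Thus each face of each $Q^+$ becomes its own *boundary cycle*, and the further edges attach to their assigned corners.

**(i)** Adding, for each boundary cycle, a new vertex adjacent to all its vertices turns $\Gamma^\circ$ into a planar graph. Moreover, the following bipartite multigraph is a tree. Its nodes are the graphs $Q^+$ and the components of $\Gamma^\circ$. Each boundary cycle gives an edge from its $Q^+$ to the component containing it.

**(ii)** Distinct components of $S$ are at distance at least $20s$ in $\Gamma$, and each satisfies (T1).

**(iii)** For each $Q$, the end of $T_Q$ is joined to $o$ by a path of $\Gamma$ whose vertices are at distance more than $2L_Q+2$ from $Q$.

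**(iv)** For each $Q$ with outer face $\varphi$, no cycle of $\Gamma_\varphi$ that is shorter than $L_Q$ and lies within distance $2L_Q+2$ of $C_\varphi$ crosses the tail an odd number of times.

In (iv), crossings are counted with a curve that runs from the hole to the end of the tail, closely along one side of the tail. The pattern and the corner assignment determine which edge ends this curve crosses.

The corner assignment is given by one edge-set variable per corner. Each auxiliary graph arises from $G'$ by deleting and adding boundedly many vertices and edges, and by reattaching edges according to these sets. So MSO$_2$ properties of the auxiliary graphs translate effectively into MSO$_2$ properties of $G'$ [5]. Planarity and connectivity are MSO$_2$-definable, and the remaining conditions concern boundedly many walks of bounded length. Hence $\psi_k$ is computable.

**Soundness.** If $G'$ is planar, use Fáry's theorem. Otherwise take choices satisfying (i)–(iv).

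By (i), every component of $\Gamma^\circ$ embeds in a sphere so that its boundary cycles bound empty holes. To see this, embed it with the added vertices. Anything drawn in a triangle of one of the resulting wheels attaches only to one edge of the rim, and can be flipped across that edge.

A thin neighbourhood of each $Q^+$ is also a sphere with holes. Glue all these surfaces along the boundary cycles. Since they are glued along a tree, the result is a sphere. Collapsing each neighbourhood onto $Q^+$ gives an embedding of $\Gamma$ that respects the corner assignment and embeds each $Q^+$ as in the pattern, up to reflection.

Place the point at infinity in a face incident with $o$. We obtain a simple drawing of $G'$ with at most $k$ crossings. By (iii), the unbounded face of each $Q$ is the one containing its tail. So $Q$ is drawn equivalently to its drawing in the pattern, and is stretchable.

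Again by (iii), a cycle as in (iv) does not separate the end of the tail from infinity. It is therefore essential exactly if it crosses the tail an odd number of times. So (iv) is (T2), and by (ii) the graph $S$ is a core. By Theorem 3.10, the drawing is stretchable.

**Completeness.** Let $G$ be non-planar with $\overline{\mathrm{cr}}(G)\le k$. Take a straight-line drawing of $G$ with at most $k$ crossings. Add the pendant paths without crossings, so that the end $o$ of one of them lies on the outer face. Let $\Gamma$ be the planarisation, and let $S$ be a core from Lemma 3.3. Its components are stretchable.

The vertex $o$ is at distance more than $6f$ from all crossing vertices. It is therefore at distance more than $5f\ge 2L_Q+3$ from each component $Q$. Let $T_Q$ consist of the first $2L_Q+3$ edges of a shortest path from $Q$ to $o$. It runs in the outer face of $Q$, and the rest of the shortest path witnesses (iii).

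The components are at distance at least $20s$ and the tails have length at most $4s+3$. So the graphs $Q^+$ are disjoint and the tails are uncrossed. We have found a pattern, and we assign the corners as in the drawing.

Cutting the sphere along the boundaries of thin neighbourhoods of the $Q^+$ yields pieces arranged in a tree. Since $\Gamma$ is connected, each piece other than these neighbourhoods contains exactly one component of $\Gamma^\circ$. This gives (i). Conditions (ii) and (iv) hold because $S$ is a core. ∎

*Proof of Theorem 1.1.* Apply Theorem 2.1 with $r$ from Lemma 4.1. If it reports $\mathrm{cr}(G)>k$, reject. If it returns a flat grid, delete an edge of $C_1$ and repeat. The graph stays connected, and by Lemma 4.1 the answer is unchanged.

After $O(n+k)$ rounds, each taking linear time for fixed $k$, we have rejected or obtained a tree decomposition of width bounded in terms of $k$. It extends to one of $G'$. We evaluate $\psi_k$ on $G'$ in linear time by Courcelle's theorem [4, 5]. All dependencies on $k$ are computable. ∎

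## 5 Prescribed drawings and crossings per edge

*Proof of Theorem 1.3.* The drawing is given by its planarisation. Reject it if it is not simple. Otherwise treat its connected components separately, ignoring those without crossings.

The proof of Lemma 3.3 constructs a core in a number of steps bounded in terms of $k$. Each step computes a shortest path, or searches a planar graph for a violation of (T1) or (T2). Mark the edges crossed by a fixed dual path from the hole to the outer face. A cycle is then essential exactly if it has an odd number of marked edges.

Each search is thus an existential first-order query of bounded size on a labelled planar graph. It can be solved, with a witness, in linear time [8]. Finally, decide whether the components of the core are stretchable, and use Theorem 3.10. ∎

*Proof of Theorem 1.4.* In Lemma 4.1, every crossing of $\mathcal D'$ is a crossing of $\mathcal D$. So Phase I preserves a bound of $c$ crossings per edge. In Phase II, use only patterns with at most $c$ crossings on each edge. ∎

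## 6 Conclusion

For any fixed number of crossings, straight edges impose only finitely many local obstructions, and this brings the rectilinear crossing number within reach of the methods used for the classical one.

Our bound $f(k)$ is a tower of exponentials of height $O(k)$, and the algorithm is not practical. Do minimal non-stretchable drawings with $k$ crossings have size polynomial in $k$? Can Theorem 1.1 be improved to linear time?

It is also natural to prescribe a part $\mathcal H$ of the drawing up to homeomorphism, as in [10], and to ask for a straight-line extension with at most $k$ crossings in total. Theorems 1.1 and 1.3 cover the cases where $\mathcal H$ is empty and where it is the whole drawing. Theorem 1.2 applies to all cases in between, but we have not combined our encoding with an arbitrary predrawn part.

## References

1. D. Bienstock. Some provably hard crossing number problems. *Discrete Comput. Geom.* 6:443–459, 1991.
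2. D. Bienstock and N. Dean. Bounds for rectilinear crossing numbers. *J. Graph Theory* 17(3):333–348, 1993.
3. É. Colin de Verdière and P. Hliněný. A unified FPT framework for crossing number problems. *ESA 2025*. arXiv:2410.00206.
4. B. Courcelle. The monadic second-order logic of graphs. I. Recognizable sets of finite graphs. *Inf. Comput.* 85(1):12–75, 1990.
5. B. Courcelle and J. Engelfriet. *Graph Structure and Monadic Second-Order Logic.* Cambridge University Press, 2012.
6. P. Eades, S.-H. Hong, G. Liotta, N. Katoh and S.-H. Poon. Straight-line drawability of a planar graph plus an edge. *WADS 2015*.
7. I. Fáry. On straight line representation of planar graphs. *Acta Sci. Math. (Szeged)* 11:229–233, 1948.
8. M. Frick and M. Grohe. Deciding first-order properties of locally tree-decomposable structures. *J. ACM* 48(6):1184–1206, 2001.
9. M. Grohe. Computing crossing numbers in quadratic time. *J. Comput. Syst. Sci.* 68(2):285–302, 2004.
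10. T. Hamm and P. Hliněný. Parameterised partially-predrawn crossing number. *SoCG 2022*. arXiv:2202.13635.
11. T. Hamm, F. Klute and I. Parada. Computing crossing numbers with topological and geometric restrictions. arXiv:2412.13092, 2024.
12. K. Kawarabayashi and B. Reed. Computing crossing number in linear time. *STOC 2007*, 382–390.
13. D. Lokshtanov, F. Panolan, S. Saurabh, R. Sharma, J. Xue and M. Zehavi. Crossing number in slightly superexponential time. *SODA 2025*, 1412–1424.
14. B. Mohar and C. Thomassen. *Graphs on Surfaces.* Johns Hopkins University Press, 2001.
15. M. Münch and I. Rutter. Parameterized algorithms for beyond-planar crossing numbers. *GD 2024*, 25:1–25:16.
16. T. Ophelders, I. Rutter, B. Speckmann and K. Verbeek. Polygon-universal graphs. *SoCG 2021*.
17. M. Patrignani. On extending a partial straight-line drawing. *Int. J. Found. Comput. Sci.* 17(5), 2006.
18. M. Schaefer. Complexity of some geometric and topological problems. *GD 2009*.
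19. M. Schaefer. The graph crossing number and its variants: a survey. *Electron. J. Combin.*, Dynamic Survey DS21.
20. A. Tarski. *A Decision Method for Elementary Algebra and Geometry.* University of California Press, 1951.
21. C. Thomassen. Rectilinear drawings of graphs. *J. Graph Theory* 12(3):335–341, 1988.
22. D. R. Wood. A simple proof of the Fáry–Wagner theorem. arXiv preprint, 2005.
23. D. R. Wood and S. Linusson. Thomassen's choosability argument revisited. *SIAM J. Discrete Math.* 24(4), 2010.

## A Additions to Section 3

*Proof of Lemma 3.4.* Reflecting if necessary, assume that the drawing of $M/uv$ has the same orientation as $M$. Let $upv$ and $uvq$ be the two faces at $uv$, listed counterclockwise. We must place $v$ strictly to the left of the directed line $up$ and strictly to the right of the directed line $uq$.

The rays $up$ and $uq$ are distinct. So these two open half-planes intersect, and their intersection contains points arbitrarily close to $u$. Place $v$ at such a point. Every other face at $v$ is a small perturbation of a face of $M/uv$ and keeps its orientation.

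Now all bounded faces of $M$ are drawn as non-degenerate counterclockwise triangles, and the outer triangle is unchanged. The resulting piecewise linear map has degree one and preserves orientation on every triangle. It is therefore an embedding. ∎

*Proof of Lemma 3.7.* We may assume that each path meets $Z_0$ and $Z_q$ only in its ends. Subject to this, choose the paths and $Z_1,\dots,Z_{q-1}$ so that the union of all paths and cycles has as few edges as possible.

A *bump* at $Z_j$ is a nontrivial subpath of some $P_x$ whose ends lie on $Z_j$ and which has no other vertex or edge on $Z_j$. It bounds a disc in the annulus together with a subpath of $Z_j$, its *base*. We must show that there are no bumps. There are none at $Z_0$ or $Z_q$.

The base of a bump contains an edge that lies on no $P_x$, since the union of the paths has no cycle. If a bump at $Z_j$ met neither $Z_{j-1}$ nor $Z_{j+1}$, we could substitute it for its base in $Z_j$ and reduce the union. So every bump meets one of these two cycles.

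Let $j$ be the least index with a bump. A path that reaches $Z_j$ has already met $Z_{j-1}$, and by the choice of $j$ it does not return there. Hence all bumps at $Z_j$ lie outside $Z_j$, and no path goes inside $Z_j$ after reaching it.

Choose a bump at $Z_j$ with an inclusion-minimal disc. If another path met its base, that path would have to leave $Z_j$ into this disc and then return to the base. This would give a bump with a smaller disc. So we can reroute the path containing the chosen bump along the base. This adds no edge to the union and removes the first edge of the bump, a contradiction. ∎

*Proof of Lemma 3.9.* Work on the sphere. Since $\Gamma$ is connected and simple and has at least four edges, every face is a disc with a boundary walk $w_1,\dots,w_\ell$ of length $\ell\ge3$.

In this face, draw $20s$ concentric cycles with vertices $(i,j)$, where $i\in\mathbb Z_\ell$ and $1\le j\le20s$. Put $(i,0)=w_i$, and join each $(i,j)$ to $(i,j-1)$ and $(i+1,j-1)$. Join all vertices of the last cycle to a new *apex*. Doing this in every face gives a triangulation $M$. As its outer face, choose a triangle at the apex of the outer face of $\Gamma$. This triangle is at distance $20s$ from $\Gamma$.

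Define a projection $\pi$ from $M$ without the apices to $\Gamma$ by $\pi(i,j)=w_i$. It fixes $\Gamma$ and maps each edge to an edge or a vertex. A path of length less than $20s$ between two components of $S$ would avoid the apices, and would project to a walk in $\Gamma$ that is no longer. So the components remain at distance at least $20s$.

Let $\varphi$ be a face of a component of $S$. The projection induces one from $M_\varphi$ without the apices to $\Gamma_\varphi$, fixing $C_\varphi$. By locality, a violation of (T1) or (T2) in $M_\varphi$ can be taken to avoid the apices.

The projection preserves sums of closed walks and does not increase lengths. So a violation of (T1) in $M_\varphi$ would give one in $\Gamma_\varphi$.

The projection is also realised by a homotopy within the inserted cylinders, and so it preserves winding numbers around the hole. A cycle violating (T2) would project to a closed walk of odd winding number, which is no longer than the cycle and no farther from $C_\varphi$. This walk contains an essential cycle violating (T2) in $\Gamma_\varphi$.

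Hence the components of $S$ are taut in $M$. ∎
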